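\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{mathrsfs,amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Bs}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
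\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\par\nobreak}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Endpoint Hadamard theory for free-boundary ideal MHD]{Hadamard well-posedness down to the Besov endpoint for the incompressible free-boundary ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible free-boundary ideal magnetohydrodynamic equations without surface tension, under the Taylor sign condition, in any dimension $d\ge2$ and on bounded domains of any topology. We prove Hadamard well-posedness with velocity, magnetic field, and boundary in $H^s$ for every $s>d/2+1$, and also in the endpoint Besov space $\Bs^{d/2+1}_{2,1}$. Nothing further is assumed about derivatives along the magnetic field. In $H^s$, a solution continues as long as the fields stay Lipschitz, the boundary stays $C^{1,1/2}$ within its chart, and the Taylor sign does not degenerate. At each positive time, the solution map is nowhere locally uniformly continuous on its whole domain. The main tool is an energy inequality of arbitrary order whose coefficients involve only pointwise norms.
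\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$. An ideal, incompressible, perfectly conducting fluid filling a bounded connected region $\Om_t\subset\R^d$ with free boundary $\Ga_t$ obeys the magnetohydrodynamic (MHD) system
\begin{equation}\label{eq:MHD}
\begin{cases}
D_tu+\nabla p=D_BB,\qquad D_tB=D_Bu&\text{in }\Om_t,\\
\diver u=\diver B=0&\text{in }\Om_t,\\
V_{\Ga_t}=u\cdot N,\quad B\cdot N=0,\quad p=0&\text{on }\Ga_t.
\end{cases}
\end{equation}
The unknowns $u$, $B$, and $p$ are the velocity, the magnetic field, and the total pressure, and
\[
D_t=\partial_t+u\cdot\nabla,\qquad D_B=B\cdot\nabla.
\]
We write $N$ for the exterior unit normal and $V_{\Ga_t}$ for the normal speed of the boundary. The Taylor sign condition is the requirement
\[
a:=-\partial_Np>0\qquad\text{on }\Ga_t.
\]
Throughout, $s_c=d/2+1$.

\subsection{Previous work}

\subsubsection{The incompressible Euler equations}
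When $B=0$, the system \eqref{eq:MHD} is the free-boundary Euler problem. Its theory for rotational flows goes back to \cite{CL,Lindblad,CS,SZ}. The range $s>s_c$ was reached by Wang, Zhang, Zhao, and Zheng \cite{WZZZ} for graph domains. Ifrim, Pineau, Tataru, and Taylor \cite{IPTT-Euler} proved Hadamard well-posedness in this range on bounded domains, together with a pointwise continuation criterion. In the whole space, the Euler equations can also be solved in the endpoint space $\Bs^{s_c}_{2,1}$ \cite{Vishik,Chae}, while for $d=2,3$ they are ill-posed in $H^{s_c}$ and in $\Bs^{s_c}_{2,q}$, $1<q<\infty$ \cite{BL15}. We know of no endpoint result for rotational flows with a free boundary. Nonuniform dependence was established in \cite{HM,Inci,BL19} for fixed domains and in \cite{Said} for water waves.

\subsubsection{The incompressible free-boundary ideal MHD equations}
Under the Taylor sign condition, a priori estimates appear in \cite{HL,Hao,LZ}, and solutions of high regularity were constructed in \cite{GW,LX}. For blow-up criteria in the presence of surface tension, see \cite{LY} and its references. Two papers are closest to the present one.

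Ifrim, Pineau, Tataru, and Taylor \cite{IPTT-MHD} proved Hadamard well-posedness for all $d\ge2$ and $s>s_c$ in the space $\mathcal Y^s$ of those $H^s$ states that also satisfy $D_Bu,D_BB\in H^{s-1/2}$. Their continuation criterion requires a bound in some $\mathcal Y^r$, $r>s_c$. A general $H^s$ state lies only in $\mathcal Y^{s-1/2}$. For such data their theorem loses half a derivative if $s>s_c+1/2$, and does not apply otherwise.

Hao and Yang \cite{HY} removed the extra condition when $d=3$, $5/2<s<4$, and the domain is diffeomorphic to a ball. They also proved nonuniform dependence near each such state for short times. Their argument relies on an energy of order four, estimated by three-dimensional Sobolev embeddings, which accounts for the restrictions on $s$ and $d$.

\subsection{Main results}

Here is a summary of our results. Precise versions are Theorems~\ref{thm:main}, \ref{thm:continuation}, and~\ref{thm:nonuniform}. Recall that $\Bs^s_{2,2}=H^s$.

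\begin{theorem}
Let $d\ge2$, and suppose that
\begin{equation}\label{eq:range}
s>s_c\ \text{ and }\ 1\le q<\infty,\qquad\text{or}\qquad (s,q)=(s_c,1).
\end{equation}
Consider \eqref{eq:MHD} under the Taylor sign condition on a bounded connected domain of arbitrary topology.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item The problem is locally Hadamard well-posed for $(u,B,\Ga)\in\Bs^s_{2,q}$. In particular, it is well-posed in $H^s$ for every $s>s_c$.
\item If $s>s_c$, a solution persists while $(u,B)$ is bounded in $W^{1,\infty}$, the boundary is bounded in $C^{1,1/2}$ and stays inside its chart, and $a$ stays away from zero.
\item For every $\tau>0$, the time-$\tau$ solution map fails to be uniformly continuous on each nonempty open subset of its domain.
\end{enumerate}
\end{theorem}

\begin{remark}
To our knowledge, the endpoint case of \textup{(i)} is new even for $B=0$. Part \textup{(ii)} uses bounds that are uniform in time; for $B=0$, the time-integrated criterion of \cite{IPTT-Euler} is stronger. We do not prove ill-posedness outside \eqref{eq:range}.
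\end{remark}

\subsubsection{Proof strategy}
We use the energy of Christodoulou and Lindblad \cite{CL}, adapted to MHD in \cite{HL,Hao}, and its leading cancellations as arranged in \cite{HY}. The difference lies in the remainders. Put $Q=D_tp$. Give weight $i-1$ to $\nabla^iu$, $\nabla^iB$, and $\nabla^iQ$, and weight $i-3/2$ to $\nabla^ip$ and to $i$ derivatives of the boundary. We construct a single function $\Lambda$ such that each bulk quantity of weight $\omega$ is pointwise at most a multiple of $\Lambda^\omega$, and a corresponding function $\lambda$ on the boundary. The energy of order $k$ controls $\Lambda^{k-1}$ in $L^2(\Om)$ and $\lambda^{k-3/2}$ in $L^2(\Ga)$. Every remainder is then estimated by adding weights, and the dimension plays no role.

The resulting inequality is linear in the Lipschitz norms of $Q$ and $D_Bp$. These two functions solve Dirichlet problems whose sources are, up to a bounded term, divergences of bounded fields. A gradient estimate in $\Bs^0_{\infty,1}$ bounds them by the endpoint norm, and also by the logarithm of a high norm. The first bound leads to (i). The second leads to (ii), in the manner of \cite{BKM,IPTT-Euler}.

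Rough solutions are limits of the smooth solutions of \cite{IPTT-MHD}, summed with frequency envelopes as in \cite{IPTT-Euler,ABITZ,HY}. As in \cite{HY}, we smooth the data and then restore the constraints by gradient corrections. We estimate the corrections by reading $B\cdot N=0$ as a linear first order equation for the boundary graph. For (iii), we follow the scheme of \cite{HY}, which combines the backward flow with the Galilean boosts of \cite{BL19}, but we place the oscillations in the velocity.

\subsubsection{Main contributions}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item \emph{The full Sobolev range and the endpoint.} We remove the conditions $d=3$ and $s<4$ and the topological hypothesis of \cite{HY}, without the magnetic regularity of \cite{IPTT-MHD}. The space $\Bs^{s_c}_{2,1}$ contains every $H^s$ with $s>s_c$, so it contains the state spaces of both papers.
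\item \emph{Energy estimates and continuation in pointwise norms.} The coefficients in Proposition~\ref{prop:energy} contain no Sobolev norm. This gives a continuation criterion without Sobolev norms, and a lifespan independent of $(s,q)$.
\item \emph{Nonuniform dependence throughout the lifespan.} The observation time need not be small, and the result also holds within the class $B=0$.
\end{enumerate}

\subsubsection{Notations}
We set $A=\nabla u$ and $\sC=\nabla B$, with $A_{ij}=\partial_ju_i$, and $\Pi=\Id-N\otimes N$. The curl is the antisymmetric part of the gradient, repeated indices are summed, and $\|\cdot\|_r$ is the $L^r$ norm. On Euclidean space, $L_j$ is a smooth Fourier cutoff with symbol equal to one for $|\xi|\le2^j$ and zero for $|\xi|\ge2^{j+1}$. We put $L_j=0$ for $j<0$ and $P_j=L_j-L_{j-1}$. The Besov norm of $\Bs^s_{r,q}$ is $\|(2^{sj}\|P_jf\|_r)_j\|_{\ell^q}$; spaces on domains are defined by restriction and spaces on surfaces by charts. We freely use Stein's extension operator and the standard embedding, trace, interpolation, product, and Moser estimates \cite{BCD}. The letter $k$ denotes an integer with $k>d/2+2$, and with $k\ge s+2$ whenever $s$ is present. Constants may depend on $d,s,q,k$ and the collar. A constant $C_K$, or one implicit in $\lesssim$, $\simeq$, or $O(\cdot)$, may also depend on the bound $K$ for the quantity \eqref{eq:K}.

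\subsubsection{Paper structure}
Section~\ref{sec:state} contains the definitions, the main theorems, and the pressure estimates. Section~\ref{sec:approx} treats smoothing and weak stability. Section~\ref{sec:energy} proves the energy inequality and deduces well-posedness and continuation. Nonuniform dependence is proved in Section~\ref{sec:nonuniform}.

\section{State space, main theorems, and coefficient estimates}\label{sec:state}

In this section, we transfer all states to one reference domain, state the theorems, and estimate the pressure and its derivatives along $D_t$ and $D_B$. The pair $(s,q)$ always satisfies \eqref{eq:range}.

\subsection{Reference collar and local states}

Let $\Om_*$ be any bounded connected domain with smooth boundary $\Ga_*$, and let $X_*$ be a smooth outward transverse field on $\Ga_*$. Denote by $(\pi_*,r_*)$ the inverse of $(y,r)\mapsto y+rX_*(y)$, $|r|<4\delta_0$. For a function $\eta$ on $\Ga_*$, put
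\[
G_\eta(y)=y+\eta(y)X_*(y),\qquad \Ga_\eta=G_\eta(\Ga_*),\qquad \rho_\eta=r_*-\eta\circ\pi_*.
\]
As in \cite{IPTT-MHD,HY}, all boundaries lie in a fixed \emph{collar} $\|\eta\|_{C^{1,\epsilon_0}}<\delta_0$, where $\epsilon_0<1/4$ and $\delta_0$ are sufficiently small positive numbers.

Fix a ball $O\Subset\Om_*$. Let $\mathscr L$ be harmonic extension from $\Ga_*$, followed by Stein extension and by multiplication with a compactly supported cutoff that equals one near $\Ga_*$ and vanishes on $O$. It maps $H^r(\Ga_*)$ to $H^{r+1/2}(\R^d)$ for $r\ge0$, and $C^{m,\alpha}(\Ga_*)$ to $C^{m,\alpha}(\R^d)$ for $m\ge1$ and $0<\alpha<1$. For $\delta_0$ small,
\[
\Xi_\eta=\Id+\mathscr L(\eta X_*)\qquad\text{satisfies}\qquad\|D\Xi_\eta-\Id\|_\infty\le\tfrac12.
\]
Thus $\Xi_\eta$ is a diffeomorphism of $\R^d$ that equals the identity on $O$ and maps $\Om_*$ onto the domain $\Om_\eta$ bounded by $\Ga_\eta$.

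A triple $U=(u,B,\Ga_\eta)$ is \emph{compatible} if $\eta\in C^{1,1/2}$ lies in the collar, $u,B\in C^1(\overline{\Om_\eta})$ are divergence-free, and $B\cdot N=0$ on $\Ga_\eta$. Its pressure solves
\begin{equation}\label{eq:p}
\Delta p=f:=\tr(\sC^2)-\tr(A^2)\quad\text{in }\Om_\eta,\qquad p=0\quad\text{on }\Ga_\eta.
\end{equation}
A \emph{state} is a compatible triple with $a>0$. We measure it by
\begin{equation}\label{eq:K}
\K(U)=1+\|u\|_{W^{1,\infty}}+\|B\|_{W^{1,\infty}}+\|\eta\|_{C^{1,1/2}}+\|a^{-1}\|_\infty+\bigl(\delta_0-\|\eta\|_{C^{1,\epsilon_0}}\bigr)^{-1}
\end{equation}
and, when it is smooth, by
\[
M_k(U)=1+\|u\|_{H^k(\Om_\eta)}+\|B\|_{H^k(\Om_\eta)}+\|\eta\|_{H^k(\Ga_*)}.
\]

\subsection{Convergence and Eulerian metrics}

A boldface letter denotes the pullback of a triple:
\[
\bU=(v,b,\eta),\qquad v=u\circ\Xi_\eta,\quad b=B\circ\Xi_\eta.
\]
Pullbacks are measured in the Banach spaces
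\[
\bH^r=H^r(\Om_*)^{2d}\times H^r(\Ga_*),\quad
\bB^s_q=\Bs^s_{2,q}(\Om_*)^{2d}\times\Bs^s_{2,q}(\Ga_*),\quad
\bC=C^1(\overline{\Om_*})^{2d}\times C^{1,1/2}(\Ga_*).
\]
With $\bB_c=\bB^{s_c}_1$, we have $\bB^s_q\hookrightarrow\bB_c\hookrightarrow\bC$. The state space $\X^s_q$ consists of the states with $\bU\in\bB^s_q$, with the metric $\|\bU-\bU'\|_{\bB^s_q}$.

\begin{lemma}\label{lem:composition}
\textup{(i)} Composition with $\Xi_\eta^{\pm1}$ is bounded on $\Bs^s_{2,q}(\R^d)$, uniformly for $\eta$ in bounded subsets of $\Bs^s_{2,q}(\Ga_*)$, and is strongly continuous in $\eta$.

\textup{(ii)} One has $\|\phi\circ\Xi_\eta^{\pm1}\|_{H^k}\le C(\|\phi\|_{H^k}+\|\nabla\phi\|_\infty\|\eta\|_{H^k})$. Hence $M_k(U)\simeq1+\|\bU\|_{\bH^k}$ if $\K(U)\le K$.
\end{lemma}

\begin{proof}
For real $\sigma>s_c$, the orientation-preserving diffeomorphisms in $\Id+H^\sigma(\R^d)$ form a topological group that acts continuously on $H^\sigma(\R^d)$ by composition \cite{IKT}. Take $\sigma=s+1/4$. For $\eta$ in a bounded set, the maps $\Xi_\eta-\Id$ are bounded in $\Bs^{s+1/2}_{2,q}$ and have a common compact support. So the $\Xi_\eta$ form a relatively compact subset of the group, and the composition operators are uniformly bounded on $H^\sigma$. They are also uniformly bounded on $L^2$. Real interpolation and the density of $H^\sigma$ in $\Bs^s_{2,q}$ give (i). Part (ii) is Moser's composition estimate, which follows from the chain rule and the Gagliardo--Nirenberg inequalities.
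\end{proof}

\begin{remark}\label{rem:topology}
By part \textup{(i)}, a state lies in $\X^s_q$ exactly when $u$, $B$, and $\eta$ are of class $\Bs^s_{2,q}$. Moreover, $U_n\to U$ exactly when $\eta_n\to\eta$ and the fields have extensions converging in $\Bs^s_{2,q}(\R^d)$ to extensions of $u$ and $B$. The Eulerian metric of \cite[Section~2.2]{HY} is built from uniformly bounded extension operators that depend strongly continuously on the domain. It therefore induces the topology of $\X^s_2$.
\end{remark}

\subsection{Hadamard well-posedness, continuation, and nonuniform dependence}

A solution in $C(I;\X^s_q)$ is a continuous curve of states that satisfies \eqref{eq:MHD} with the pressure \eqref{eq:p}. The time derivatives of $u$, $B$, and $\eta$ are then continuous, and the equations hold pointwise.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $(s,q)$ satisfy \eqref{eq:range}. Each $U_0\in\X^s_q$ generates a unique maximal solution $U\in C([0,T_*);\X^s_q)$, with $T_*=T_*(U_0)>0$. For every $T<T_*$ there is a neighborhood $\mathscr U$ of $U_0$ whose solutions exist on $[0,T]$ with a common bound for $\K$, and the solution map
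\[
\Phi:\mathscr U\longrightarrow C([0,T];\X^s_q)
\]
is continuous. If $s>s_c$, then $T_*$ has a positive lower bound that depends only on upper bounds for $\|\bU_0\|_{\bB^s_q}$ and $\K(U_0)$.
\end{theorem}

\begin{theorem}\label{thm:continuation}
If $s>s_c$ and $T_*<\infty$, then $\limsup_{t\uparrow T_*}\K(U(t))=\infty$. Consequently, $T_*(U_0)$ is the same in all the spaces \eqref{eq:range} that contain $U_0$.
\end{theorem}

For $\tau>0$, let $\Phi(\tau)$ be the time-$\tau$ map on the open set $\mathscr D_\tau=\{U_0\in\X^s_q:T_*(U_0)>\tau\}$.

\begin{theorem}\label{thm:nonuniform}
Let $\tau>0$, $\overline U\in\mathscr D_\tau$, and let $\mathscr O\subset\mathscr D_\tau$ be a neighborhood of $\overline U$. There are $U_n,U_n'\in\mathscr O$ with the same boundary and magnetic field, whose velocities differ by constant vectors tending to zero, such that the velocities at time $\tau$ satisfy
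\[
\liminf_{n\to\infty}\|u_n'(\tau)-u_n(\tau)\|_{\Bs^s_{2,q}(O)}>0.
\]
If the magnetic field of $\overline U$ is zero, so is that of $U_n$ and $U_n'$.
\end{theorem}

Since $\Xi_\eta=\Id$ on $O$, this rules out uniform continuity both in the metric of $\X^s_q$ and in the Eulerian metric of \cite{HY}. The two main theorems of \cite{HY} are thus contained in the case $d=3$, $q=2$, $s<4$.

\subsection{Coefficient estimates and pressure continuity}

For a state $U$, let $Q\in H^1_0(\Om)$ solve
\begin{equation}\label{eq:Q}
\Delta Q=\diver F+g,\qquad F=(3A+A^T)\nabla p+2(\sC A-A\sC)B,\qquad g=2\tr(A^3-A\sC^2),
\end{equation}
and set
\[
\Q(U)=1+\|Q\|_{W^{1,\infty}}+\|D_Bp\|_{W^{1,\infty}}.
\]
Lemma~\ref{lem:pressure} will show that $Q=D_tp$ along solutions. For two states, define
\[
\D(U_1,U_2)=\int_{\Om_1\cap\Om_2}\bigl(|u_1-u_2|^2+|B_1-B_2|^2\bigr)\,dx+\int_{\Ga_1\cap\Om_2}\frac{p_2^2}{a_1}\,dS+\int_{\Ga_2\cap\Om_1}\frac{p_1^2}{a_2}\,dS.
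\]
We take the following four facts from \cite{IPTT-MHD}, where they are proved in every dimension and for general topology.

\begin{theorem}[Ifrim, Pineau, Tataru, and Taylor]\label{thm:IPTT}\mbox{}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.6em]
\item \textup{\cite[Theorems~1.9 and~1.11]{IPTT-MHD}} A smooth state generates a smooth local solution. This solution extends smoothly beyond any finite time up to which $\K$ and $M_k$ remain bounded.
\item \textup{\cite[Theorem~4.1]{IPTT-MHD}} Let $U_1,U_2$ be smooth solutions with $\K\le K$, and let $\Q_i=1+\|D_tp_i\|_{W^{1,\infty}}+\|D_Bp_i\|_{W^{1,\infty}}$. Then
\[
\D(U_1(t),U_2(t))\le C_K\exp\Bigl(C_K\int_0^t(\Q_1+\Q_2)\Bigr)\D(U_1(0),U_2(0)).
\]
\item \textup{\cite[Theorem~1.6]{IPTT-MHD}} A given state generates at most one solution on $[0,T]$ with $\K$ bounded and $D_tp,D_Bp\in L^1_tW^{1,\infty}_x$.
\item \textup{\cite[Proposition~A.14]{IPTT-MHD}} If $\Ga_\eta$ lies in the collar, $\sigma\ge2$, and $\phi=0$ on $\Ga_\eta$, then
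\[
\|\phi\|_{H^\sigma(\Om_\eta)}\le C\bigl(\|\Delta\phi\|_{H^{\sigma-2}(\Om_\eta)}+(1+\|\eta\|_{H^{\sigma-1/2}})\|\phi\|_{C^1}\bigr).
\]
\end{enumerate}
\end{theorem}

The criterion behind (a) asks for a bound in one space $\mathcal Y^r$ with $r>s_c$. A bound for $M_k$ gives this with $r=k-1/2$, because $H^{k-1}$ is an algebra.

\begin{lemma}\label{lem:gradient}
Let $\Ga_\eta$ lie in the collar, with $\|\eta\|_{C^{1,1/2}}\le K$. Suppose that $\phi\in H^1_0(\Om_\eta)$ solves $\Delta\phi=\diver F+g$, where $F$ is defined on $\R^d$. Then
\[
\|\phi\|_{C^1(\overline{\Om_\eta})}\lesssim\|F\|_{\Bs^0_{\infty,1}(\R^d)}+\|g\|_\infty.
\]
\end{lemma}

\begin{proof}
Schauder theory for equations in divergence form \cite[Theorems~8.33 and~8.34]{GT}, applied on $\Om_*$, gives
\begin{equation}\label{eq:schauder}
\|\phi\|_{C^{1,1/2}}\lesssim\|F\|_{C^{1/2}}+\|g\|_\infty.
\end{equation}
This handles $g$ and $P_0F$. For $l\ge1$, let $\phi_l\in H^1_0$ solve $\Delta\phi_l=\diver P_lF$, and put $h_l=\Delta^{-1}\diver P_lF$ on $\R^d$. The function $\phi_l-h_l$ is harmonic in $\Om_\eta$. By the maximum principle, Bernstein's inequality, and \eqref{eq:schauder},
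\[
\|\phi_l\|_\infty\le2\|h_l\|_\infty\lesssim2^{-l}\|P_lF\|_\infty,\qquad\|\phi_l\|_{C^{1,1/2}}\lesssim2^{l/2}\|P_lF\|_\infty.
\]
Hence $\|\phi_l\|_{C^1}\lesssim\|\phi_l\|_\infty^{1/3}\|\phi_l\|_{C^{1,1/2}}^{2/3}\lesssim\|P_lF\|_\infty$. Now sum over $l$.
\end{proof}

\begin{lemma}\label{lem:pressure}
Let $U$ be a state with $\K(U)\le K$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item One has $\|p\|_{C^{1,1/2}}\lesssim1$. Both $p\circ\Xi_\eta\in C^{1,1/2}$ and $\K$ depend continuously on $\bU\in\bC$. There is $\kappa_K>0$ such that each compatible triple $U'$ with $\|\bU'-\bU\|_\bC\le\kappa_K$ is a state with $\K(U')\le2K$.
\item If $\|\bU\|_{\bB_c}\le R$, then $\Q(U)\le C(K,R)$.
\item If $U$ is smooth, then
\[
\Q\lesssim\log(2+M_k),\qquad\|p\|_{H^{k+1/2}}\lesssim M_k,\qquad\|Q\|_{H^k}\lesssim\Q M_k.
\]
\item Along any solution in $C([0,T];\X^{s_c}_1)$, one has $D_tp=Q$ for almost every $t$.
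\end{enumerate}
\end{lemma}

\begin{proof}
We argue in four steps.

\step{Step 1. The pressure.}
The first bound is \eqref{eq:schauder}. Write $\Xi=\Xi_\eta$ and $\mathsf J=\det D\Xi$. On $\Om_*$,
\[
\diver\bigl(\mathsf J(D\Xi)^{-1}(D\Xi)^{-T}\nabla(p\circ\Xi)\bigr)=\mathsf J\,f\circ\Xi.
\]
On bounded subsets of $\bC$, the coefficients are Lipschitz functions of $\bU$ with values in $C^{1/2}$, and the right side is Lipschitz with values in $L^\infty$. Subtracting two such equations and applying the Schauder estimate shows that $p\circ\Xi\in C^{1,1/2}$ is Lipschitz in $\bU$. So is $a\circ G_\eta\in C^0$. This proves (i).

\step{Step 2. Lipschitz bounds for $Q$ and $D_Bp$.}
Since $\diver B=0$, we have in distributions
\begin{equation}\label{eq:DBp}
\Delta D_Bp=\diver F',\qquad F'=(\sC+\sC^T)\nabla p+fB.
\end{equation}
The function $D_Bp$ is continuous and vanishes on $\Ga$. By the maximum principle, it agrees with the solution of \eqref{eq:DBp} given by Lemma~\ref{lem:gradient} whenever that lemma applies.

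Extend $\nabla p$ to $C^{1/2}(\R^d)$. In case (ii), Lemma~\ref{lem:composition} extends $u$ and $B$ to $\Bs^{s_c}_{2,1}(\R^d)$. Then $A$, $\sC$, and $B$ belong to the algebra $\Bs^{d/2}_{2,1}\subset\Bs^0_{\infty,1}$. Multiplication by a $C^{1/2}$ function preserves $\Bs^0_{\infty,1}$. Thus $F$ and $F'$ are bounded in $\Bs^0_{\infty,1}$, and Lemma~\ref{lem:gradient} gives (ii).

In case (iii), use Stein extensions of $u$ and $B$. Then $F$ and $F'$ are $O(1)$ in $L^\infty$ and $O(M_k)$ in $C^{1/2}$. Therefore
\[
\Q\lesssim1+\sum_{l\ge0}\min\{1,2^{-l/2}M_k\}\lesssim\log(2+M_k).
\]

\step{Step 3. High norms.}
The tame product estimate gives $\|f\|_{H^{k-1}}\lesssim M_k$. Theorem~\ref{thm:IPTT}(d) with $\sigma=k+1/2$ then gives the bound for $p$. Now $F$ and $g$ are polynomials in $B,A,\sC,\nabla p$, each of which is $O(1)$ in $L^\infty$ and $O(M_k)$ in $H^{k-1}$. Hence $\|\Delta Q\|_{H^{k-2}}\lesssim M_k$, and (d) with $\sigma=k$ gives the bound for $Q$.

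\step{Step 4. Identification of $D_tp$.}
We pass to Lagrangian variables, as in \cite[Section~4.4]{HY}. The flow $Y(t):\Om_0\to\Om_t$ of $u$ is a volume-preserving $C^1$ diffeomorphism. The matrix $H=(DY)^{-1}(DY)^{-T}$ is Lipschitz in $t$ with values in $L^\infty$, and $\varpi=p\circ Y\in H^1_0(\Om_0)$ solves
\begin{equation}\label{eq:lagr}
\diver(H\nabla\varpi)=f\circ Y.
\end{equation}
Uniformly in time, $u,B\in H^2$ and $p\in H^2_{\rm loc}$. So $D_tu=\sC B-\nabla p$ and $D_tB=AB$ are bounded in $L^\infty\cap H^1_{\rm loc}$. It follows that $A\circ Y=D(u\circ Y)(DY)^{-1}$ and $\sC\circ Y$ are Lipschitz in $t$ with values in $L^2_{\rm loc}$, with
\[
D_tA=\nabla D_tu-A^2,\qquad D_t\sC=\nabla D_tB-\sC A.
\]
For a vector field $z$, incompressibility gives $\tr(A\nabla z)=\diver(Az)$, and likewise for $\sC$. Thus
\[
D_tf=2\diver(\sC AB-A\sC B+A\nabla p)+2\tr(A^3-A\sC^2).
\]
All the products here are bounded functions, so $f\circ Y$ is Lipschitz in $t$ with values in $H^{-1}(\Om_0)$. By \eqref{eq:lagr} and coercivity, $\varpi$ is Lipschitz in $t$ with values in $H^1_0$. Differentiate \eqref{eq:lagr}, use $\partial_tH=-(DY)^{-1}((A+A^T)\circ Y)(DY)^{-T}$, and return to $\Om_t$. We find that $D_tp\in H^1_0(\Om_t)$ and
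\[
\Delta D_tp=D_tf+\diver((A+A^T)\nabla p),
\]
which is \eqref{eq:Q}.
\end{proof}

\section{Smooth approximations and weak stability}\label{sec:approx}

In this section, we approximate a rough state by smooth compatible triples with sharp bounds in $\bH^0$ and $\bH^k$. We then express the stability estimate of Theorem~\ref{thm:IPTT}(b) in the norm of $\bH^0$.

\subsection{Compatible smoothing and frequency envelopes}

Let $U\in\X^s_q$, with $\bU=(v,b,\eta)$. On $\Ga_*$, define a tangent vector field and a function by
\begin{equation}\label{eq:Zw}
Z=D\pi_*(G_\eta)\,b,\qquad w=\nabla r_*(G_\eta)\cdot b.
\end{equation}
Then $(B\cdot\nabla\rho_\eta)\circ G_\eta=w-Z\eta$, where $Z\eta$ is the derivative of $\eta$ along $Z$. Magnetic tangency therefore reads
\begin{equation}\label{eq:tangency}
Z\eta=w.
\end{equation}
By the trace theorem, $Z$ and $w$ lie in the algebra $\Bs^{s-1/2}_{2,q}(\Ga_*)$. So $Z\eta$ is half a derivative smoother than $\nabla\eta$.

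Fix a finite atlas of $\Ga_*$ and a subordinate partition of unity $(\chi_\alpha)$. In each chart choose cutoffs with $\chi'_\alpha=1$ on $\operatorname{supp}\chi_\alpha$ and $\chi''_\alpha=1$ on $\operatorname{supp}\chi'_\alpha$. We regard
\[
\zeta_\alpha=\chi_\alpha\eta,\qquad Z_\alpha=\chi''_\alpha Z,\qquad w_\alpha=Z_\alpha\cdot\nabla\zeta_\alpha=\chi_\alpha w+\eta\,Z\chi_\alpha
\]
as functions on $\R^{d-1}$; the last equality is \eqref{eq:tangency}. Let $\mathscr E$ be the Stein extension from $\Om_*$, and set
\begin{gather*}
\beta_l=2^{sl}\Bigl(\|P_l\mathscr Ev\|_2+\|P_l\mathscr Eb\|_2+\sum_\alpha\|P_l\zeta_\alpha\|_2\Bigr)+2^{(s-1/2)l}\sum_\alpha\bigl(\|P_lZ_\alpha\|_2+\|P_lw_\alpha\|_2\bigr),\\
c_j=2^{-j/4}+\sum_{l\ge0}2^{-|j-l|/4}\beta_l,\qquad \vartheta_J=\sum_{j\ge J}2^{(s_c-s)j}c_j.
\end{gather*}
The map $U\mapsto c=(c_j)_{j\geq0}$ is continuous from $\X^s_q$ to $\ell^q$ and is bounded on bounded sets. Moreover,
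\begin{equation}\label{eq:slow}
\beta_j\le c_j\le2^{|j-l|/4}c_l,\qquad 2^{(k-s)j}c_j\ge1.
\end{equation}
We use \eqref{eq:slow} to sum geometric series without further comment. By \eqref{eq:range}, $\vartheta_J$ is continuous in $U$ and tends to zero as $J\to\infty$. If $s>s_c$, this convergence is uniform on bounded sets. We write $c_{\ge J}$ for the tail $(c_j)_{j\ge J}$.

\begin{lemma}\label{lem:sum}
Suppose that $\|\bV_{j+1}-\bV_j\|_{\bH^0}\le2^{-sj}c_j$ for $J\le j<J'$ and $\|\bV_j\|_{\bH^k}\le2^{(k-s)j}c_j$ for $J\le j\le J'$. Then
\[
\|\bV_{J'}-\bV_J\|_{\bB^s_q}\le C\|c_{\ge J}\|_{\ell^q},\qquad\|\bV_{J'}-\bV_J\|_{\bB_c}\le C\vartheta_J.
\]
\end{lemma}

\begin{proof}
Extend or localize each component of $\bV_{j+1}-\bV_j$ to a function $z_j$ on Euclidean space. Then $2^{sm}\|P_mz_j\|_2\le C\min\{2^{s(m-j)},2^{(k-s)(j-m)}\}c_j$, and Young's inequality for sequences gives the first bound. For the second, replace $(s,q,c_j)$ by $(s_c,1,2^{(s_c-s)j}c_j)$.
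\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $U\in\X^s_q$ and $\K(U)\le K$. For $j\ge j_0(K)$ there are smooth compatible triples $S_jU$, independent of $(s,q,k)$, whose pullbacks $\bU^j$ satisfy
\begin{equation}\label{eq:smoothing}
\|\bU^j-\bU\|_{\bH^0}\lesssim2^{-sj}c_j,\qquad\|\bU^j\|_{\bH^k}\lesssim2^{(k-s)j}c_j.
\end{equation}
Consequently, $\|\bU^j-\bU\|_{\bB^s_q}\lesssim\|c_{\ge j}\|_{\ell^q}$ and $\|\bU^j-\bU\|_{\bB_c}\lesssim\vartheta_j$.
\end{lemma}

\begin{proof}
The last sentence follows from \eqref{eq:smoothing} and Lemma~\ref{lem:sum}. We prove \eqref{eq:smoothing} in five steps, writing $h=2^{-j}$.

\step{Step 1. Smoothing and projection.}
Set
\[
\eta_j=\sum_\alpha\chi'_\alpha L_j\zeta_\alpha,\qquad v_j'=L_j\mathscr Ev,\qquad b_j'=L_j\mathscr Eb.
\]
The envelope gives
\begin{equation}\label{eq:raw}
\|(v_j',b_j',\eta_j)-\bU\|_{\bH^0}\lesssim h^sc_j,\qquad\|v_j'\|_{H^k}+\|b_j'\|_{H^k}+\|\eta_j\|_{H^k}\lesssim h^{s-k}c_j.
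\end{equation}
The bound on $\K$ gives
\begin{equation}\label{eq:raw-infty}
\|\eta_j-\eta\|_\infty+\|b_j'-\mathscr Eb\|_\infty\lesssim h,\qquad\|(v_j',b_j')\|_{W^{1,\infty}}\lesssim1,\qquad\|\eta_j\|_{C^{m,1/2}}\le C_{K,m}h^{1-m}
\end{equation}
for $m\ge1$. Also $\|\eta_j-\eta\|_{C^{1,\epsilon_0}}\lesssim h^{1/2-\epsilon_0}$, so $\eta_j$ lies in the collar for $j\ge j_0(K)$. Let $\Xi_j,\Om_j,\Ga_j,G_j,\rho_j,N_j$ be the objects attached to $\eta_j$, and put $u_j'=v_j'\circ\Xi_j^{-1}$ and $B_j'=b_j'\circ\Xi_j^{-1}$.

In $L^2(\Om_j)$, let $\nabla\varphi_j$ be the orthogonal projection of $u_j'$ onto $\nabla H^1_0(\Om_j)$, and let $\nabla\psi_j$ be that of $B_j'$ onto $\nabla H^1(\Om_j)$. The triple
\[
S_jU=(u_j'-\nabla\varphi_j,\ B_j'-\nabla\psi_j,\ \Ga_j)
\]
is smooth and compatible. Since $\|D^m\Xi_j\|_\infty\le C_{K,m}h^{1-m}$, we have $\|\phi\circ\Xi_j\|_{H^k}\lesssim\|\phi\|_{H^k}+h^{-k}\|\phi\|_2$. In view of \eqref{eq:raw}, it is enough to show that
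\begin{equation}\label{eq:corrections}
\|(\nabla\varphi_j,\nabla\psi_j)\|_{L^2(\Om_j)}\lesssim h^sc_j,\qquad\|(\nabla\varphi_j,\nabla\psi_j)\|_{H^k(\Om_j)}\lesssim h^{s-k}c_j.
\end{equation}

\step{Step 2. The dyadic form of tangency.}
Fix $\alpha$, and let $e_l=L_{l-3}Z_\alpha\cdot\nabla P_l\zeta_\alpha$. This function has frequencies $2^{l-2}\le|\xi|\le2^{l+2}$. With $\widetilde P_l=L_{l+2}-L_{l-3}$,
\[
e_l=P_lw_\alpha-P_l\bigl((Z_\alpha-L_{l-3}Z_\alpha)\cdot\nabla\zeta_\alpha\bigr)-[P_l,L_{l-3}Z_\alpha]\cdot\nabla\widetilde P_l\zeta_\alpha.
\]
The first two terms are $O(2^{-(s-1/2)l}c_l)$ in $L^2$, because $\nabla\zeta_\alpha$ is bounded. Since $Z_\alpha$ is Lipschitz, the commutator has norm $O(2^{-l})$ on $L^2$, so the third term is $O(2^{-sl}c_l)$. Hence
\begin{equation}\label{eq:el}
\|e_l\|_2\lesssim2^{-(s-1/2)l}c_l.
\end{equation}

\step{Step 3. The normal defect.}
Define $Z^j,w^j$ by \eqref{eq:Zw}, with $(\eta_j,b_j')$ in place of $(\eta,b)$. We claim that
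\begin{equation}\label{eq:defect}
\|Z(\eta-\eta_j)\|_{H^{-1/2}(\Ga_*)}\lesssim h^sc_j,\qquad\|w^j-Z^j\eta_j\|_{H^{k-1/2}(\Ga_*)}\lesssim h^{s-k}c_j.
\end{equation}
For the first bound, write $\eta-\eta_j=\sum_\alpha\chi'_\alpha(\Id-L_j)\zeta_\alpha$. The terms in which $Z$ falls on $\chi'_\alpha$ are $O(h^sc_j)$ in $L^2$. In the others,
\[
Z_\alpha\cdot\nabla(\Id-L_j)\zeta_\alpha=\sum_{l>j}\bigl(e_l+(Z_\alpha-L_{l-3}Z_\alpha)\cdot\nabla P_l\zeta_\alpha\bigr).
\]
Each summand is $O(2^{-sl}c_l)$ in $H^{-1/2}$, by \eqref{eq:el} and the bound $\|Z_\alpha-L_{l-3}Z_\alpha\|_\infty\lesssim2^{-l}$.

For the second bound, \eqref{eq:raw}, \eqref{eq:raw-infty}, and the trace and Moser estimates give
\[
\|Z^j\|_{H^{k-1/2}}+\|w^j\|_{H^{k-1/2}}\lesssim h^{s-k}c_j,\qquad\|Z^j-Z\|_\infty\lesssim h.
\]
This controls $w^j$ and the terms of $Z^j\eta_j$ in which $Z^j$ falls on $\chi'_\alpha$. With $R_\alpha=\chi''_\alpha Z^j-L_jZ_\alpha$, the remaining terms are $\chi'_\alpha$ times
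\[
\chi''_\alpha Z^j\cdot\nabla L_j\zeta_\alpha=R_\alpha\cdot\nabla L_j\zeta_\alpha+\sum_{l\le j}e_l+\sum_{m\le j}P_mZ_\alpha\cdot\nabla L_{\min\{m+2,j\}}\zeta_\alpha.
\]
We have $\|R_\alpha\|_\infty\lesssim h$ and $\|R_\alpha\|_{H^{k-1/2}}\lesssim h^{s-k}c_j$. The tame product estimate therefore bounds the first term in $H^{k-1/2}$ by
\[
C_K\bigl(h\cdot h^{s-k-1/2}c_j+h^{s-k}c_j\bigr)\lesssim h^{s-k}c_j.
\]
In each of the two sums, the term of index $m$ has frequencies $|\xi|\lesssim2^m$ and $L^2$ norm $O(2^{-(s-1/2)m}c_m)$. These sums thus contribute $O(\sum_{m\le j}2^{(k-s)m}c_m)=O(h^{s-k}c_j)$. This proves \eqref{eq:defect}.

\step{Step 4. The corrections in $L^2$.}
The field $\widetilde B=(\mathscr Eb)\circ\Xi_\eta^{-1}$ is a Lipschitz extension of $B$. Let $\phi\in H^1(\Om_j)$. Since $\diver\widetilde B=0$ in $\Om=\Om_\eta$,
\begin{equation}\label{eq:green}
\int_{\Om_j}B_j'\cdot\nabla\phi=\int_{\Om_j}(B_j'-\widetilde B)\cdot\nabla\phi-\int_{\Om_j\setminus\Om}\phi\diver\widetilde B+\int_{\Ga_j}\phi\,\widetilde B\cdot N_j\,dS.
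\end{equation}
We show that each term on the right is $O(h^sc_j\|\phi\|_{H^1})$. For the first,
\[
\|B_j'-\widetilde B\|_{L^2(\Om_j)}\lesssim\|b_j'-b\|_{L^2(\Om_*)}+\|\Xi_j-\Xi_\eta\|_2\lesssim h^sc_j.
\]
The second is bounded by $C_K\int_{\Ga_*}|\eta_j-\eta|\,\phi^*\,dS$, where $\phi^*(y)$ is the supremum of $|\phi|$ over the transverse segment $-2\delta_0<r<\eta_j(y)$. The one-dimensional Sobolev inequality gives $\|\phi^*\|_2\lesssim\|\phi\|_{H^1}$.

The third term equals $\int_{\Ga_*}(\phi\,\widetilde B\cdot\nabla\rho_j)(G_j)\,\mathcal J(y,\eta_j(y))\,dS$, where $\mathcal J$ is the smooth Jacobian of the collar coordinates. The function $\widetilde B\cdot\nabla\rho_j$ is Lipschitz along transverse segments, so \eqref{eq:tangency} gives
\[
(\widetilde B\cdot\nabla\rho_j)(G_j)=w-Z\eta_j+O(|\eta_j-\eta|)=Z(\eta-\eta_j)+O(|\eta_j-\eta|).
\]
Now use \eqref{eq:defect} and $\|\phi(G_j)\mathcal J(\cdot,\eta_j)\|_{H^{1/2}}\lesssim\|\phi\|_{H^1}$.

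Taking $\phi=\psi_j$, normalized to have mean zero, and using Poincar\'e's inequality gives $\|\nabla\psi_j\|_2\lesssim h^sc_j$. The same argument applies to the velocity with $\phi=\varphi_j$, and then \eqref{eq:green} has no boundary term.

\step{Step 5. The corrections in $H^k$.}
By \eqref{eq:raw-infty}, the dilated domain $h^{-1}\Om_j$ has boundary charts of unit size whose derivatives of every order are bounded independently of $j$. Apply the classical local estimates for the Neumann problem on unit balls, after subtracting local means, and sum over a cover of bounded overlap. On the dilated domain this gives
\[
\|\nabla\psi\|_{H^k}\lesssim\|\nabla\psi\|_2+\|\Delta\psi\|_{H^{k-1}}+\|\partial_N\psi\|_{H^{k-1/2}}.
\]
After dilation, $|\nabla\rho_j|^{\pm1}$ has bounded derivatives, so $\partial_N\psi$ may be multiplied by this factor. The lower order parts of the last two norms are absorbed by interpolation between the left side and $\|\nabla\psi\|_2$. Returning to the original scale, we obtain
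\[
\|\nabla\psi_j\|_{H^k}\lesssim h^{-k}\|\nabla\psi_j\|_2+\|\Delta\psi_j\|_{H^{k-1}}+\|(\nabla\psi_j\cdot\nabla\rho_j)\circ G_j\|_{H^{k-1/2}(\Ga_*)}.
\]
The first term is $O(h^{s-k}c_j)$ by Step~4. So is the second, by $\Delta\psi_j=\diver B_j'$, \eqref{eq:raw}, and Lemma~\ref{lem:composition}(ii). The function in the third term is $w^j-Z^j\eta_j$, which is covered by \eqref{eq:defect}. The Dirichlet problem for $\varphi_j$ obeys the same estimate without the boundary term. This proves \eqref{eq:corrections}.
\end{proof}

\subsection{Weak comparison along smooth solutions}

\begin{proposition}\label{prop:weak}
If $U_1,U_2$ are smooth solutions with $\K\le K$ on $[0,t]$, then
\[
\|\bU_1(t)-\bU_2(t)\|_{\bH^0}\le C_K\exp\Bigl(C_K\int_0^t\bigl(\Q(U_1)+\Q(U_2)\bigr)\Bigr)\|\bU_1(0)-\bU_2(0)\|_{\bH^0}.
\]
\end{proposition}

\begin{proof}
We first show that there is $h_K>0$ such that
\begin{equation}\label{eq:D-equiv}
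\D(U_1,U_2)^{1/2}\simeq\|\bU_1-\bU_2\|_{\bH^0}\qquad\text{if }\|\eta_1-\eta_2\|_\infty\le h_K.
\end{equation}
Since $a_i\ge1/K$ and $\nabla p_i\in C^{1/2}$, we have $-\nabla p_i\cdot X_*\simeq1$ in an interior band of fixed width. Thus $p_2(G_{\eta_1})\simeq\eta_2-\eta_1$ where $\eta_1<\eta_2$, and symmetrically. The boundary part of $\D$ is therefore comparable to $\|\eta_1-\eta_2\|_2^2$; compare \cite[Section~3.2]{HY}.

Let $\widetilde u_2$ be a Lipschitz extension of $u_2$, and put $z=u_1-\widetilde u_2$ on $\Om_1$. Then
\[
v_1-v_2=z\circ\Xi_{\eta_1}+O(|\Xi_{\eta_1}-\Xi_{\eta_2}|),
\]
and the error is $O(\|\eta_1-\eta_2\|_2)$ in $L^2$. The reflection $(y,r)\mapsto(y,2\eta_2(y)-r)$ sends $\Om_1\setminus\overline{\Om_2}$ into $\Om_1\cap\Om_2$. It distorts volume boundedly and moves points by $O(|\eta_1-\eta_2|)$. As $z$ is Lipschitz,
\[
\|z\|_{L^2(\Om_1)}\lesssim\|z\|_{L^2(\Om_1\cap\Om_2)}+\|\eta_1-\eta_2\|_2.
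\]
The same holds for the magnetic fields, and \eqref{eq:D-equiv} follows.

By Theorem~\ref{thm:IPTT}(b), the asserted inequality holds as long as the condition in \eqref{eq:D-equiv} does. Call its right side $\mathcal R(t)$. The $C^1$ bounds give $h_K'>0$ such that $\|\eta_1-\eta_2\|_2\le h_K'$ implies that condition. If $\mathcal R(t)<h_K'$, the condition persists on $[0,t]$ by continuity. Otherwise the left side, which is $O(1)$, is at most $C_K\mathcal R(t)/h_K'$.
\end{proof}

\section{Higher order estimates with pointwise control}\label{sec:energy}

In this section, we prove the energy inequality and combine it with Section~\ref{sec:approx} to obtain Theorems~\ref{thm:main} and~\ref{thm:continuation}. In the first two subsections, $U$ is smooth and $\K(U)\le K$.

\subsection{Local frequency functions}

The next lemma rests on pointwise interpolation through the maximal function, a device due to Hedberg \cite{Hedberg}; see also \cite{MS}.

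\begin{lemma}\label{lem:frequency}
There are functions $\Lambda\ge1$ on $\Om$ and $\lambda\ge1$ on $\Ga$ with
\begin{equation}\label{eq:frequency-int}
\int_\Om\Lambda^{2k-2}\,dx+\int_\Ga\lambda^{2k-3}\,dS\lesssim M_k^2
\end{equation}
such that, almost everywhere in $\Om$,
\begin{equation}\label{eq:frequency}
|\nabla^iu|+|\nabla^iB|+\Q^{-1}|\nabla^iQ|\lesssim\Lambda^{i-1}\quad(1\le i\le k),\qquad|\nabla^ip|\lesssim\Lambda^{i-3/2}\quad(2\le i\le k).
\end{equation}
For $i\le k-1$, the same bounds hold on $\Ga$ with $\lambda$ in place of $\Lambda$.
\end{lemma}

\begin{proof}
We treat the bulk and the boundary in turn.

\step{Step 1. The bulk.}
Let $\phi$ be the Stein extension of $u$, $B$, $Q/\Q$, or $p$. Take $(\sigma,m)=(1,k)$ in the first three cases and $(\sigma,m)=(3/2,k+1/2)$ in the last. By Lemma~\ref{lem:pressure}, $\|P_l\phi\|_\infty\lesssim2^{-\sigma l}$ and $\|\phi\|_{H^m}\lesssim M_k$. Put
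\[
\mu_\phi=1+\mathcal M\bigl((1-\Delta)^{m/2}\phi\bigr),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\|\mu_\phi\|_{L^2(\Om)}\lesssim M_k$ and
\[
|\nabla^iP_l\phi|\lesssim\min\{2^{(i-\sigma)l},2^{(i-m)l}\mu_\phi\}.
\]
In all four cases $m-\sigma=k-1$. For $\sigma<i<m$, split the sum over $l$ at $2^{(k-1)l}\simeq\mu_\phi$ to get $|\nabla^i\phi|\lesssim\mu_\phi^{(i-\sigma)/(k-1)}$. Define $\Lambda$ by
\[
\Lambda^{k-1}=\sum_\phi\mu_\phi+|\nabla^ku|+|\nabla^kB|+\Q^{-1}|\nabla^kQ|.
\]
This gives \eqref{eq:frequency} and the bulk part of \eqref{eq:frequency-int}.

\step{Step 2. The boundary.}
For $2\le i\le k-1$, let $W=\nabla^i\phi$ and $\omega=i-\sigma$, so that $1/2\le\omega\le k-2$. By \eqref{eq:frequency}, $|W|\lesssim\Lambda^\omega$ and $|\nabla W|\lesssim\Lambda^{\omega+1}$. The exponent $\nu=(2k-3)/\omega$ exceeds one, and the $W^{1,1}$ trace inequality gives
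\[
\int_\Ga|W|^\nu\,dS\lesssim\int_\Om\bigl(|W|^\nu+|W|^{\nu-1}|\nabla W|\bigr)\,dx\lesssim\int_\Om\Lambda^{2k-2}\,dx.
\]
Take $\lambda=1+\sum|W|^{1/\omega}$, summed over these finitely many $W$.
\end{proof}

Put $\Theta=\Pi^{\otimes k}\nabla^kp$ on $\Ga$. In a chart of $\Ga_*$, let $\partial^m$ denote the array of all coordinate derivatives of order $m$. We identify functions on $\Ga$ with their pullbacks by $G_\eta$.

\begin{lemma}\label{lem:boundary}
In each chart,
\[
|\partial^k\eta|\lesssim|\Theta|+\lambda^{k-2},\qquad|\Theta|\lesssim|\partial^k\eta|+\lambda^{k-2},\qquad|\Pi^{\otimes k}\nabla^kQ|\lesssim\Q\bigl(|\partial^k\eta|+\lambda^{k-3/2}\bigr).
\]
\end{lemma}

\begin{proof}
Write $G=G_\eta$. If $\phi$ vanishes on $\Ga$, differentiating $\phi\circ G=0$ a total of $m\ge2$ times gives
\begin{equation}\label{eq:faa}
\nabla^m\phi[\partial G,\dots,\partial G]+\nabla\phi\cdot\partial^mG=-\sum\nabla^i\phi[\partial^{m_1}G,\dots,\partial^{m_i}G].
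\end{equation}
The sum is finite, and each of its terms has $2\le i\le m-1$, all $m_l\ge1$, and $m_1+\dots+m_i=m$. The vectors $\partial G$ form a uniformly nondegenerate tangent frame, so the first array in \eqref{eq:faa} has size comparable to $|\Pi^{\otimes m}\nabla^m\phi|$.

Let $2\le m\le k$, and assume inductively that
\begin{equation}\label{eq:induction}
|\partial^n\eta|+|\partial^nG|\lesssim\lambda^{n-3/2}\qquad(2\le n<m).
\end{equation}
Then $\partial^mG=X_*\partial^m\eta+O(\lambda^{m-2})$. In each term of the sum, every $m_l$ is less than $m$ and at least one is $\ge2$. Hence
\begin{equation}\label{eq:Gproduct}
\prod_{l=1}^i|\partial^{m_l}G|\lesssim\lambda^{\sum_l(m_l-1)-1/2}=\lambda^{m-i-1/2}.
\end{equation}
Take $\phi=p$. Each term of the sum is $O(\lambda^{i-3/2}\lambda^{m-i-1/2})=O(\lambda^{m-2})$, and $|\nabla p\cdot X_*|=a\,|N\cdot X_*|\simeq1$. Therefore $|\partial^m\eta|$ and $|\Pi^{\otimes m}\nabla^mp|$ bound each other up to $O(\lambda^{m-2})$. For $m\le k-1$, Lemma~\ref{lem:frequency} then gives \eqref{eq:induction} for $n=m$. For $m=k$, we obtain the first two claims.

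Finally take $\phi=Q$ and $m=k$. By \eqref{eq:Gproduct}, each term of the sum is $O(\Q\lambda^{i-1}\lambda^{k-i-1/2})=O(\Q\lambda^{k-3/2})$. Since $|\nabla Q|\le\Q$, the third claim follows.
\end{proof}

\subsection{The energy of order $k$}

We extend $\Pi$ into the fluid by means of the pressure. Fix a smooth map $\mathsf n$ from $\R^d$ to the closed unit ball with $\mathsf n(\xi)=-\xi/|\xi|$ for $|\xi|\ge1/K$, and set
\[
\gamma=\Id-\mathsf n(\nabla p)\otimes\mathsf n(\nabla p).
\]
Then $0\le\gamma\le\Id$ in $\Om$ and $\gamma=\Pi$ on $\Ga$. Along a solution,
\[
D_t\nabla p=\nabla Q-A^T\nabla p,\qquad D_B\nabla p=\nabla D_Bp-\sC^T\nabla p.
\]
It follows that
\begin{equation}\label{eq:gamma}
|D_t\gamma|+|D_B\gamma|\lesssim\Q,\qquad|\nabla\gamma|\lesssim|\nabla^2p|\lesssim\Lambda^{1/2}.
\end{equation}
Let $\langle\cdot,\cdot\rangle_\gamma$ be the pairing that contracts each of the $k$ derivative indices with $\gamma$, and let $|\cdot|_\gamma$ be its seminorm. Define
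\[
E_k=1+\frac12\int_\Om\bigl(|\nabla^ku|_\gamma^2+|\nabla^kB|_\gamma^2+|\nabla^{k-1}\curl u|^2+|\nabla^{k-1}\curl B|^2\bigr)\,dx+\frac12\int_\Ga\frac{|\Theta|^2}{a}\,dS.
\]

\begin{lemma}\label{lem:coercive}
One has $E_k\simeq M_k^2$.
\end{lemma}

\begin{proof}
We recall the algebraic inequality from \cite{CL}: for a unit vector $n$ and $\Pi_n=\Id-n\otimes n$,
\begin{equation}\label{eq:divcurl}
|\nabla^kz|\le C\bigl(|\Pi_n^{\otimes k}\nabla^kz|+|\nabla^{k-1}\curl z|+|\nabla^{k-1}\diver z|\bigr).
\end{equation}
To check it in dimension $d$, let $n$ be the last basis vector and suppose that the right side vanishes. The tensor $\nabla^kz$ is then symmetric in all $k+1$ indices and trace-free, and its entries with at most one index equal to $d$ are zero. The trace condition expresses an entry with $m+2$ indices equal to $d$ through entries with $m$ such indices. So the tensor vanishes, and \eqref{eq:divcurl} follows from the equivalence of norms in finite dimensions.

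At each point, $\gamma\ge\Pi_n$ for some unit vector $n$, and tensor powers preserve this inequality. Hence the bulk part of $E_k$ is comparable to $\|\nabla^ku\|_2^2+\|\nabla^kB\|_2^2$. By H\"older's inequality and \eqref{eq:frequency-int}, $\|\lambda^{k-2}\|_{L^2(\Ga)}\lesssim M_k^\theta$ with $\theta=(2k-4)/(2k-3)<1$. Lemma~\ref{lem:boundary} now gives
\[
E_k^{1/2}\lesssim M_k\lesssim E_k^{1/2}+M_k^\theta,
\]
and the last term is absorbed by Young's inequality.
\end{proof}

\begin{proposition}\label{prop:energy}
A smooth solution with $\K\le K$ satisfies $\frac d{dt}E_k\le C_K\Q E_k$. Consequently,
\begin{align}
M_k(t)&\le C_K\exp\Bigl(C_K\int_0^t\Q\Bigr)M_k(0),\label{eq:growth}\\
\log M_k(t)&\le e^{C_Kt}\bigl(\log M_k(0)+C_K\bigr).\label{eq:loggrowth}
\end{align}
In particular, a smooth solution continues as a smooth solution as long as $\K$ stays bounded.
\end{proposition}

\begin{proof}
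We argue in three steps. For an ordered $k$-tuple $I$, let $\partial_I$ be the corresponding derivative.

\step{Step 1. Bulk terms.}
Apply $\partial_I$ to \eqref{eq:MHD}. The commutators with $D_t$ and $D_B$ are sums of products of a derivative of order $i$ and one of order $k+1-i$ of $u$ or $B$, where $1\le i\le k$. By \eqref{eq:frequency},
\begin{equation}\label{eq:differentiated}
D_t\partial_Iu=D_B\partial_IB-\nabla\partial_Ip+O(\Lambda^{k-1}),\qquad D_t\partial_IB=D_B\partial_Iu+O(\Lambda^{k-1}).
\end{equation}
Using \eqref{eq:gamma}, \eqref{eq:frequency-int}, and $\diver u=0$, we obtain
\[
\frac d{dt}\frac12\int_\Om\bigl(|\nabla^ku|_\gamma^2+|\nabla^kB|_\gamma^2\bigr)=\int_\Om D_B\langle\nabla^ku,\nabla^kB\rangle_\gamma-\int_\Om\langle\nabla^ku_m,\partial_m\nabla^kp\rangle_\gamma+O(\Q M_k^2).
\]
The first integral on the right vanishes, because $\diver B=0$ and $B\cdot N=0$. In the second, integrate $\partial_m$ by parts. The only interior term comes from $\nabla\gamma$, and its integrand is
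\[
O\bigl(|\nabla\gamma|\,|\nabla^ku|\,|\nabla^kp|\bigr)=O\bigl(\Lambda^{1/2}\Lambda^{k-1}\Lambda^{k-3/2}\bigr)=O(\Lambda^{2k-2}).
\]
Therefore
\begin{equation}\label{eq:bulk}
\frac d{dt}\frac12\int_\Om\bigl(|\nabla^ku|_\gamma^2+|\nabla^kB|_\gamma^2\bigr)=-\int_\Ga\Theta_I\,\partial_Iu\cdot N\,dS+O(\Q M_k^2).
\end{equation}
Antisymmetrizing \eqref{eq:differentiated} in the vector index and one derivative index removes the pressure. The magnetic terms again integrate to zero, so the curl part of $E_k$ has derivative $O(M_k^2)$.

\step{Step 2. Boundary terms.}
We have
\begin{equation}\label{eq:Dtp}
D_t\partial_Ip=\partial_IQ-\sum_{\varnothing\ne S\subset\{1,\dots,k\}}\partial_{I_S}u\cdot\nabla\partial_{I_{S^c}}p,
\end{equation}
where $I_S$ is the subtuple with positions in $S$. Since $\Theta$ is tangential in every index,
\[
\tfrac12D_t|\Theta|^2=\Theta_I\,D_t\partial_Ip+\Theta\cdot(D_t\Pi^{\otimes k})\nabla^kp.
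\]
We sort the contributions by the size of $S$.

The identity $D_tN=-\Pi A^TN$ gives $\Pi D_t\Pi=\Pi A^T(\Id-\Pi)$. The term $S=\{l\}$ of \eqref{eq:Dtp} applies $-\Pi A^T$ to the $l$th index of $\nabla^kp$ and $\Pi$ to the others. Adding the term in which $D_t$ falls on the $l$th factor of $\Pi^{\otimes k}$ leaves $-\Pi A^T\Pi$ in that index. Together, these terms contribute $O(|\Theta|^2)$.

Since $\nabla p=-aN$, the term $|S|=k$ contributes $a\,\Theta_I\,\partial_Iu\cdot N$.

If $|S|=i$ with $2\le i\le k-1$, then $2\le k+1-i\le k-1$, and Lemma~\ref{lem:frequency} gives
\[
|\nabla^iu|\,|\nabla^{k+1-i}p|\lesssim\lambda^{i-1}\lambda^{k-i-1/2}=\lambda^{k-3/2}.
\]
The term $\Theta_I\partial_IQ$ involves only $\Pi^{\otimes k}\nabla^kQ$, which is estimated in Lemma~\ref{lem:boundary}. Altogether,
\[
\tfrac12D_t|\Theta|^2=a\,\Theta_I\,\partial_Iu\cdot N+O\bigl(\Q\,(|\Theta|^2+\lambda^{2k-3})\bigr).
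\]
Moreover, $D_ta=-\partial_NQ-aN\cdot AN=O(\Q)$, and the surface measure changes at the rate $\tr(\Pi A)=O(1)$. By \eqref{eq:frequency-int} and Lemma~\ref{lem:coercive},
\begin{equation}\label{eq:surface}
\frac d{dt}\frac12\int_\Ga\frac{|\Theta|^2}{a}\,dS=\int_\Ga\Theta_I\,\partial_Iu\cdot N\,dS+O(\Q M_k^2).
\end{equation}

\step{Step 3. Conclusion.}
The boundary integrals in \eqref{eq:bulk} and \eqref{eq:surface} cancel. Lemma~\ref{lem:coercive} gives the differential inequality, and \eqref{eq:growth} follows. By Lemma~\ref{lem:pressure}(iii), the function $y=\log(2+E_k)$ satisfies $y'\le C_Ky$. Since $y=2\log M_k+O(1)$, this gives \eqref{eq:loggrowth}. The last assertion follows from \eqref{eq:loggrowth} and Theorem~\ref{thm:IPTT}(a).
\end{proof}

\subsection{Frequency envelopes and the rough flow}

Given $U_0\in\X^s_q$, let $c$ and $\vartheta_J$ be computed from $U_0$. Let $U_j$ be the smooth solution with initial value $S_jU_0$, whenever this triple is a state.

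\begin{proposition}\label{prop:local}
Given $K$ and $R$, there is $\vartheta_*>0$, and for each $J\ge j_0(K)$ there is $T=T(K,R,J)>0$, with the following property. If
\begin{equation}\label{eq:data}
\K(U_0)<K,\qquad\|\bU_0\|_{\bB^s_q}<R,\qquad\vartheta_J<\vartheta_*,
\end{equation}
then $U_0$ generates a solution $U\in C([0,T];\X^s_q)$ with $\K\le2K$, and
\begin{equation}\label{eq:tail}
\sup_{0\le t\le T}\|\bU(t)-\bU_j(t)\|_{\bB^s_q}\le C\|c_{\ge j}\|_{\ell^q}\qquad(j\ge J),
\end{equation}
where $C=C(K,R)$. If $U_0$ also belongs to another space $\X^{s'}_{q'}$ in the range \eqref{eq:range}, then $U\in C([0,T];\X^{s'}_{q'})$ with the same $T$.
\end{proposition}

\begin{proof}
We argue in two steps. Constants $C$ depend on $K$ and $R$.

\step{Step 1. A common lifespan.}
Choose $0<\kappa\le1$ so that the ball of radius $\kappa$ in $\bB_c$ lies in the ball of radius $\kappa_K$ in $\bC$. By Lemma~\ref{lem:smoothing}, $\|\bU_j(0)-\bU_0\|_{\bB_c}\le C\vartheta_*$ for $j\ge J$. For small $\vartheta_*$ this is less than $\kappa/2$, so $S_jU_0$ is a state by Lemma~\ref{lem:pressure}(i).

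Fix $J'>J$. Consider an interval $[0,t_1]\subset[0,1]$ on which $U_J,\dots,U_{J'}$ exist and satisfy
\begin{equation}\label{eq:bootstrap}
\|\bU_j(t)-\bU_0\|_{\bB_c}\le\kappa.
\end{equation}
On this interval, Lemma~\ref{lem:pressure} gives $\K(U_j)\le2K$ and $\Q(U_j)\le C$. By \eqref{eq:smoothing}, \eqref{eq:growth}, and Proposition~\ref{prop:weak},
\begin{equation}\label{eq:two-bounds}
\|\bU_j(t)\|_{\bH^k}\le C2^{(k-s)j}c_j,\qquad\|\bU_{j+1}(t)-\bU_j(t)\|_{\bH^0}\le C2^{-sj}c_j.
\end{equation}
Lemma~\ref{lem:sum} yields $\|\bU_j(t)-\bU_J(t)\|_{\bB_c}\le C\vartheta_*$.

Next, \eqref{eq:MHD} and the bound on $\K$ show that $\partial_tu_J$, $\partial_tB_J$, and $\partial_t\eta_J$ are $O(1)$ in $L^\infty$. Hence $\|\partial_t\bU_J\|_{\bH^0}\le C$. Interpolation with \eqref{eq:two-bounds} gives
\[
\|\bU_J(t)-\bU_J(0)\|_{\bB_c}\le C_Jt^{1-s_c/k},
\]
with $C_J$ depending only on $K,R,J$. Thus the left side of \eqref{eq:bootstrap} is at most $C\vartheta_*+C_Jt^{1-s_c/k}$. Choose first $\vartheta_*$ and then $T\le1$ so that this is at most $\kappa/2$ for $t\le T$. By Proposition~\ref{prop:energy}, no $U_j$ breaks down while \eqref{eq:bootstrap} holds. A continuity argument therefore gives \eqref{eq:bootstrap} and \eqref{eq:two-bounds} on $[0,T]$. As $J'$ was arbitrary, they hold for all $j\ge J$.

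\step{Step 2. The limit.}
By \eqref{eq:two-bounds} and Lemma~\ref{lem:sum}, $\bU_j$ converges in $C([0,T];\bB^s_q)$, and its limit $\bU$ satisfies \eqref{eq:tail} and $\bU(0)=\bU_0$. The convergence also holds in $C([0,T];\bC)$, so the pulled-back pressures converge in $C^{1,1/2}$. Hence the constraints, the bound $\K\le2K$, the bulk equations, and the kinematic condition $\partial_t\eta=(u\cdot\nabla\rho_\eta)\circ G_\eta$ all pass to the limit.

The derivation of \eqref{eq:two-bounds} used only the bounds on $\K$ and $\Q$, and $S_jU_0$ does not depend on the indices. If $U_0\in\X^{s'}_{q'}$, then \eqref{eq:two-bounds} also holds with $s'$, the corresponding envelope, and any $k\ge s'+2$ with $k>d/2+2$. The sequence then converges in $C([0,T];\bB^{s'}_{q'})$.
\end{proof}

\subsection{Uniqueness and continuous dependence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $U_0\in\X^s_q$ satisfies \eqref{eq:data} for suitable $K,R,J$, so Proposition~\ref{prop:local} gives existence. If $s>s_c$, then $J$ can be chosen in terms of $K$ and $R$ alone, which gives the lower bound for $T_*$. Along any solution in $C([0,T];\X^s_q)$, Lemma~\ref{lem:pressure}(i), (ii), and (iv) bound $\K$, $\|D_tp\|_{W^{1,\infty}}$, and $\|D_Bp\|_{W^{1,\infty}}$. Uniqueness follows from Theorem~\ref{thm:IPTT}(c).

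The conditions \eqref{eq:data} define an open set. Let $U_0^n\to U_0$ in this set, with envelopes $c^n\to c$ in $\ell^q$, solutions $U^n$, and smooth approximations $U^n_j$. Fix $j\ge J$. By Proposition~\ref{prop:weak}, \eqref{eq:smoothing}, and \eqref{eq:two-bounds}, uniformly on $[0,T]$,
\begin{align*}
\|\bU^n_j-\bU_j\|_{\bH^0}&\le C\bigl(\|\bU_0^n-\bU_0\|_{\bH^0}+2^{-sj}(c_j^n+c_j)\bigr),\\
\|\bU^n_j-\bU_j\|_{\bH^k}&\le C2^{(k-s)j}(c_j^n+c_j).
\end{align*}
Interpolation gives $\limsup_n\sup_t\|\bU^n_j-\bU_j\|_{\bB^s_q}\le Cc_j$. Together with \eqref{eq:tail}, this yields
\[
\limsup_{n\to\infty}\sup_{0\le t\le T}\|\bU^n(t)-\bU(t)\|_{\bB^s_q}\le C\|c_{\ge j}\|_{\ell^q}.
\]
Letting $j\to\infty$ proves continuity on the local time interval.

Finally, let $T<T_*(U_0)$ be arbitrary. The compact set $U([0,T])$ is covered by finitely many open sets of the form \eqref{eq:data}. Take the smallest of their existence times and apply the local result finitely many times. This gives the neighborhood $\mathscr U$, the common bound for $\K$, and continuity on $[0,T]$.
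\end{proof}

\subsection{Continuation of rough solutions}

\begin{proof}[Proof of Theorem~\ref{thm:continuation}]
Suppose that $T_*<\infty$ and $\K(U(t))\le K$ on $[0,T_*)$. Put $\varepsilon=(s-s_c)/4$ and $\sigma=s-2\varepsilon>s_c$. We argue in three steps.

\step{Step 1. Estimates with a small loss.}
Take any state on the trajectory as the initial state $U_0$. Let $C_0$ denote constants that may depend on $U_0$, but not on $j$ or $t$. Consider a time interval $[0,t]\subset[0,1]$ on which $\K(U_j),\K(U_{j+1})\le2K$. By \eqref{eq:smoothing}, $M_k(U_j(0))\le C_02^{(k-s)j}$. So \eqref{eq:loggrowth} and Lemma~\ref{lem:pressure}(iii) give
\[
M_k(U_j(t))\le C_02^{(k-s)e^{C_Kt}j},\qquad\int_0^t\Q(U_j)\le C_Ktj+C_0,
\]
and the same for $U_{j+1}$. Insert the second bound in Proposition~\ref{prop:weak}. We find $\tau\in(0,1]$, depending on $K$ but \emph{not on $U_0$}, such that for $t\le\tau$,
\begin{equation}\label{eq:loss}
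\|\bU_j(t)\|_{\bH^k}\le C_02^{(k-s+\varepsilon)j},\qquad\|\bU_{j+1}(t)-\bU_j(t)\|_{\bH^0}\le C_02^{(\varepsilon-s)j}.
\end{equation}
By interpolation,
\begin{equation}\label{eq:loss-sigma}
\|\bU_{j+1}(t)-\bU_j(t)\|_{\bH^\sigma}\le C_02^{-\varepsilon j}.
\end{equation}
We now move the time origin so that $T_*\le\tau$, and keep the resulting $U_0$ fixed.

\step{Step 2. A bound in $\bH^\sigma$.}
Recall that $\bH^\sigma\hookrightarrow\bC$. Choose $J$ so large that $\|\bU_j(0)-\bU_0\|_\bC\le\kappa_K/2$ for $j\ge J$, and so that the bounds \eqref{eq:loss-sigma}, summed over $j\ge J$, control a $\bC$ distance of at most $\kappa_K/4$.

Fix $T<T_*$. By Theorem~\ref{thm:main} and Proposition~\ref{prop:energy}, $U_{J'}$ exists on $[0,T]$ for large $J'$, and $\bU_{J'}\to\bU$ in $C([0,T];\bB^s_q)$. Take $J'>J$ with $\|\bU_{J'}-\bU\|_\bC\le\kappa_K/4$ on $[0,T]$. As long as
\[
\|\bU_j(t)-\bU(t)\|_\bC\le\kappa_K\qquad(J\le j\le J'),
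\]
we have $\K(U_j)\le2K$, so these solutions continue and satisfy \eqref{eq:loss-sigma}. Summing from $j$ to $J'$ improves the displayed bound to $\kappa_K/2$. It therefore holds on all of $[0,T]$. By \eqref{eq:loss} and \eqref{eq:loss-sigma},
\[
\sup_{t\le T}\|\bU_{J'}(t)\|_{\bH^\sigma}\le C_02^{(k-s+\varepsilon)J}.
\]
The right side depends on neither $J'$ nor $T$. Hence $\bU$ is bounded in $\bH^\sigma$ on $[0,T_*)$.

\step{Step 3. Extension.}
Apply Proposition~\ref{prop:local} with the indices $(\sigma,2)$. Since $\sigma>s_c$, the states $U(t)$, $t<T_*$, have a common existence time. By the last sentence of that proposition, their solutions remain in $\X^s_q$ for this time. This contradicts the maximality of $T_*$.

For the second assertion, the lifespan in $\X^s_q$ is at most the lifespan in $\X^{s_c}_1$. If it were smaller, $\K$ would stay bounded up to its end, contrary to the first assertion.
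\end{proof}

\section{Nonuniform dependence of the solution map}\label{sec:nonuniform}

In this section, we prove Theorem~\ref{thm:nonuniform} by the method of \cite[Section~5]{HY}. Theorem~\ref{thm:main} makes the backward flow available on any interval of existence.

\subsection{Backward reduction and terminal packets}

Let $\mathfrak R(u,B,\Ga)=(-u,B,\Ga)$. If $U(t)$ is a solution on $[0,\tau]$, then so is $\mathfrak RU(\tau-t)$. By Theorem~\ref{thm:main}, $\Phi(\tau)$ is therefore a homeomorphism from $\mathscr D_\tau$ onto the open set $\mathfrak R\mathscr D_\tau$, with inverse $\mathfrak R\Phi(\tau)\mathfrak R$.

Choose balls $O'\Subset O''\Subset O$ and $\chi\in C_c^\infty(O)$ with $\chi=1$ on $O''$. Let $\mathbf e_1,\mathbf e_2$ be the first two basis vectors of $\R^d$, and put
\[
z_n=n^{-s-1}(\mathbf e_1\partial_2-\mathbf e_2\partial_1)\bigl(\chi\sin(nx_1)\bigr),\qquad h_n=\frac\pi n\mathbf e_1.
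\]

\begin{lemma}\label{lem:packets}
The fields $z_n$ are divergence-free and bounded in $\Bs^s_{2,q}(\R^d)$, and
\[
\liminf_{n\to\infty}\|z_n(\cdot-h_n)-z_n\|_{\Bs^s_{2,q}(O')}>0.
\]
\end{lemma}

\begin{proof}
We have $\|z_n\|_2\le Cn^{-s}$ and $\|z_n\|_{H^k}\le Cn^{k-s}$, and interpolation gives the upper bound. For large $n$, the difference equals $2n^{-s}\cos(nx_1)\mathbf e_2$ on $O'$. Its norms in $L^2(O')$ and $H^1(O')$ are comparable to $n^{-s}$ and $n^{1-s}$. The lower bound follows from $\|\phi\|_{H^1}\le C\|\phi\|_2^{1-1/s}\|\phi\|_{\Bs^s_{2,q}}^{1/s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonuniform}]
We argue in three steps.

\step{Step 1. The data.}
Shrink $\mathscr O$ to a ball of radius $2r$ about $\overline U$ whose solutions satisfy $\K\le K$ on $[0,\tau]$. Write $\Phi(\tau)\overline U=(\overline u,\overline B,\overline\Ga)$, and let $V_n=(\overline u+\delta z_n,\overline B,\overline\Ga)$. These triples are compatible, and their pullbacks lie within $C\delta$ of that of $\Phi(\tau)\overline U$ in $\bB^s_q$. Fix $\delta>0$ so small that every $V_n$ is a state and $U_n=\Phi(\tau)^{-1}V_n$ lies within distance $r$ of $\overline U$.

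Let $U_n'$ be obtained from $U_n$ by adding the constant $h_n/\tau$ to the velocity. This does not change the pressure, so $U_n'\in\mathscr O$ for large $n$. The equation $D_tB=AB$ is linear along particle paths. Hence, if the magnetic field of $\overline U$ vanishes, so do those of $V_n$, $U_n$, and $U_n'$.

\step{Step 2. The Galilean boost.}
Translate the solution $\Phi(t)U_n$ by $h=th_n/\tau$ and add $h_n/\tau$ to its velocity. The result solves \eqref{eq:MHD} with initial state $U_n'$. Its functions $a$, $D_tp$, and $D_Bp$ are translates of the original ones.

The translated boundary is the zero set of $\rho_\eta(\cdot-h)$. This function is bounded in $C^{1,1/2}$ and has transverse derivative $1+O(|h|^{1/2})$. By the implicit function theorem, the boundary is a graph $\eta^h$ with $\|\eta^h\|_{C^{1,1/2}}\lesssim1$ and $\|\eta^h-\eta\|_\infty\lesssim|h|$. Interpolation shows that $\eta^h-\eta\to0$ in $C^{1,\epsilon_0}$ as $n\to\infty$, uniformly in $t$. For large $n$, the boosted solution thus stays in the collar with $\K$ bounded. By Theorem~\ref{thm:IPTT}(c), it equals $\Phi(t)U_n'$.

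\step{Step 3. Separation.}
On $O'$, for large $n$,
\[
u_n'(\tau)-u_n(\tau)=\delta\bigl(z_n(\cdot-h_n)-z_n\bigr)+\bigl(\overline u(\cdot-h_n)-\overline u\bigr)+h_n/\tau.
\]
Since $q<\infty$, translations are strongly continuous on $\Bs^s_{2,q}$. So the last two terms tend to zero in $\Bs^s_{2,q}(O')$, and Lemma~\ref{lem:packets} finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABITZ} T. Alazard, N. Burq, M. Ifrim, D. Tataru, and C. Zuily, \emph{Nonlinear interpolation and the flow map for quasilinear equations}, preprint, 2024.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BKM} J. T. Beale, T. Kato, and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{BL15} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).
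\bibitem{BL19} J. Bourgain and D. Li, \emph{Galilean boost and non-uniform continuity for incompressible Euler}, Comm. Math. Phys. 372 (2019).
\bibitem{Chae} D. Chae, \emph{Local existence and blow-up criterion for the Euler equations in the Besov spaces}, Asymptot. Anal. 38 (2004).
\bibitem{CL} D. Christodoulou and H. Lindblad, \emph{On the motion of the free surface of a liquid}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007).
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{GW} X. Gu and Y. Wang, \emph{On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations}, J. Math. Pures Appl. 128 (2019).
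\bibitem{Hao} C. Hao, \emph{On the motion of free interface in ideal incompressible MHD}, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem{HL} C. Hao and T. Luo, \emph{A priori estimates for free boundary problem of incompressible inviscid magnetohydrodynamic flows}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{HY} C. Hao and S. Yang, \emph{Hadamard well-posedness and nonuniform dependence for the incompressible free-boundary ideal MHD equations}, arXiv:2610.26268.
\bibitem{Hedberg} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{HM} A. A. Himonas and G. Misio\l ek, \emph{Non-uniform dependence on initial data of solutions to the Euler equations of hydrodynamics}, Comm. Math. Phys. 296 (2010).
\bibitem{IPTT-Euler} M. Ifrim, B. Pineau, D. Tataru, and M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, Ann. PDE 11 (2025); arXiv:2309.05625.
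\bibitem{IPTT-MHD} M. Ifrim, B. Pineau, D. Tataru, and M. A. Taylor, \emph{Sharp well-posedness for the free boundary MHD equations}, arXiv:2412.15625.
\bibitem{Inci} H. Inci, \emph{On the regularity of the solution map of the incompressible Euler equation}, Dyn. Partial Differ. Equ. 12 (2015).
\bibitem{IKT} H. Inci, T. Kappeler, and P. Topalov, \emph{On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. 226 (2013).
\bibitem{Lindblad} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005).
\bibitem{LX} S. Liu and Z. Xin, \emph{On the free boundary problems for the ideal incompressible MHD equations}, Calc. Var. Partial Differential Equations (2025).
\bibitem{LZ} C. Luo and J. Zhang, \emph{A regularity result for the incompressible magnetohydrodynamics equations with free surface boundary}, Nonlinearity 33 (2020).
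\bibitem{LY} T. Luo and S. Yang, \emph{Low-regularity a priori estimates, blow-up criterion, and self-intersection singularities for free-boundary ideal magnetohydrodynamics with surface tension}, arXiv:2607.00891.
\bibitem{MS} V. Maz'ya and T. Shaposhnikova, \emph{On pointwise interpolation inequalities for derivatives}, Math. Bohem. 124 (1999).
\bibitem{Said} A. Rimah Said, \emph{A geometric proof of the quasi-linearity of the water-waves system}, SIAM J. Math. Anal. 55 (2023).
\bibitem{SZ} J. Shatah and C. Zeng, \emph{Geometry and a priori estimates for free boundary problems of the Euler equation}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{Vishik} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998).
\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao, and Y. Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, Mem. Amer. Math. Soc. 270 (2021).
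\end{thebibliography}

\end{document}
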